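\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\del}{del}
\DeclareMathOperator{\aut}{aut}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Kn}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The threshold constant for Ramsey properties of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

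\begin{abstract}
We prove that the threshold for the Ramsey property $G_{n,p}\to(H)_r$ is asymptotic to a constant multiple of $n^{-1/m_2(H)}$, for every number of colours $r$ and every strictly $2$-balanced, collapsible graph $H$ that contains a cycle, other than $K_3$ and $K_{2,t}$. This covers all cliques with at least four vertices and all cycles of length at least five, and for these graphs it answers a question of Friedgut, Kuperwasser, Samotij, and Schacht.

The proof has two independent parts. First, for every strictly $2$-balanced $H$ with a cycle, we transfer nearly proper colourings between random graphs of different orders. Second, we turn nearly proper colourings into proper ones at the price of an arbitrarily small decrease in density.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Call an $r$-colouring of the edges of a graph $G$ \emph{proper} if no copy of a given graph $H$ is monochromatic, and write $G\to(H)_r$ if there is no proper colouring. R\"odl and Ruci\'nski~\cite{RR} showed that, when $H$ contains a cycle, $G_{n,p}$ acquires this property between two constant multiples of $n^{-1/m_2(H)}$. Here $m_2(H)$ is the largest value of $(e_F-1)/(v_F-2)$ over subgraphs $F\subseteq H$ with at least three vertices.

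The natural next goal is to replace the two constants by one. Building on Friedgut's criterion~\cite{Fri}, Friedgut, R\"odl, Ruci\'nski, and Tetali~\cite{FRRT} proved that the threshold is sharp for triangles in two colours, and Schacht and Schulenburg~\cite{SS} extended this to a larger class of graphs. To state the most general result of this kind, say that $H$ is \emph{strictly $2$-balanced} if only $H$ itself attains $m_2(H)$. It is \emph{collapsible} if, whenever $a$ is an end of an edge $e$, some graph $H-f$ has a homomorphism to $H-e$ that sends both ends of the edge $f$ to $a$. Cliques and cycles have both properties.

\begin{thm}[Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS}]\label{thm:FKSS}
Let $H$ be strictly $2$-balanced, collapsible, and not a forest, and let $r\ge2$. The property $G_{n,p}\to(H)_r$ has a sharp threshold at $c(n)\cdot n^{-1/m_2(H)}$, for some function $c(n)$ bounded away from zero and infinity.
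\end{thm}

Friedgut's criterion treats each $n$ separately, so it cannot prevent $c(n)$ from oscillating. The authors of~\cite{FKSS} ask whether $c(n)$ has a limit, and Conlon~\cite{Con} describes the form of the threshold as wide open. Our main result answers the question for all graphs in Theorem~\ref{thm:FKSS} whose edges cannot be covered by two vertices.

\begin{thm}\label{thm:main}
Let $H$ be a strictly $2$-balanced, collapsible graph that is not a forest, not $K_3$, and not of the form $K_{2,t}$. For every $r\ge2$, there is a constant $c^*=c^*(H,r)\in(0,\infty)$ such that, for every $\eps>0$,
\[
\lim_{n\to\infty}\Pr\big(G_{n,p}\to(H)_r\big)=
\begin{cases}
1&\text{if }p\ge(c^*+\eps)\,n^{-1/m_2(H)},\\
0&\text{if }p\le(c^*-\eps)\,n^{-1/m_2(H)}.
\end{cases}
\]
In particular, this holds for $K_t$ with $t\ge4$ and for $C_\ell$ with $\ell\ge5$.
\end{thm}

\subsection{Nearly proper colourings}
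Put $p_0=n^{-1/m_2(H)}$ and $N=p_0n^2/2$. Let $\del(G)$ be the least number of edges whose deletion leaves a properly $r$-colourable graph. Theorem~\ref{thm:main} is a consequence of the following two results.

\begin{thm}\label{thm:transfer}
Let $H$ be strictly $2$-balanced and not a forest, and let $r\ge2$ and $c>0$. If $\Ex\del(G_{n,cp_0})=o(N)$ along some sequence of values of $n$, then the same holds along all $n$.
\end{thm}

\begin{thm}\label{thm:repair}
Let $H$ and $r$ be as in Theorem~\ref{thm:main} and let $0<c<c'$. If $\Ex\del(G_{n,c'p_0})=o(N)$, then a.a.s.\ $G_{n,cp_0}$ has a proper $r$-colouring.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c^*$ be the supremum of all $c$ with $\Ex\del(G_{n,cp_0})=o(N)$. Theorem~\ref{thm:repair} gives the $0$-statement, and $0<c^*<\infty$ then follows from~\cite{RR}. Suppose that $G_{n,cp_0}$ is colourable with probability bounded away from zero along a subsequence. The variance of $\del(G_{n,cp_0})$ is $O(N)$ by the Efron--Stein inequality, so its mean is $o(N)$ along that subsequence. By Theorem~\ref{thm:transfer}, $c\le c^*$.
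\end{proof}

\begin{remark}
The graphs $K_3$ and $K_{2,t}$ are excluded only from Theorem~\ref{thm:repair}. Thus we do not settle the case of the triangle, which is singled out in~\cite{Con}. For it, we obtain only that the threshold for being $\Omega(N)$-far from colourable has a limiting constant. The proof does not yield the value of $c^*$.
\end{remark}

\subsection{Related work}
The corresponding question for random $k$-SAT, the satisfiability conjecture, was recently resolved by Carenini~\cite{Car}; see also~\cite{OAI} and, for hypergraph $2$-colouring,~\cite{Zak}. The usual way to compare such problems at different sizes is the interpolation method~\cite{BGT}. It needs independent constraints and a convexity property, and our problem has neither. For Gaussian spin glasses, convexity has now been dispensed with, see~\cite{CHI}. Lee, Lee, and Seo~\cite{LLS} proved sharp thresholds for Ramsey multiplicity in $G_{n,p}$, also without convergence of the constant.

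We borrow several ideas. The entropy functional of Section~\ref{sec:models} is a version of Bowen's $f$-invariant~\cite{Bow} and of the inequalities of Backhausz and Szegedy~\cite{BS}. Pinning is due to Montanari~\cite{Mon}, and its use in cavity computations for planted models follows Coja-Oghlan, Krzakala, Perkins, and Zdeborov\'a~\cite{CKPZ}. Lemma~\ref{lem:regen}\ref{it:endo} is an endogeny statement in the sense of Aldous and Bandyopadhyay~\cite{AB}. Section~\ref{sec:repair} relies on the results of~\cite{FKSS} about list colouring and rainbow constellations.

\subsection{Organisation}
Section~\ref{sec:outline} outlines the argument and Section~\ref{sec:tools} collects two tools. Section~\ref{sec:models} reduces Theorem~\ref{thm:transfer} to two propositions, which are proved in Sections~\ref{sec:extract} and~\ref{sec:plant}. Section~\ref{sec:repair} proves Theorem~\ref{thm:repair} and depends only on Section~\ref{sec:tools}.

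\section{An outline of the proof}\label{sec:outline}

\subsection{Changing the order of the graph}
At density $cp_0$, the copies of $H$ form a hypergraph on the edges of $G_{n,p}$ that looks locally like a tree. From nearly proper colourings along a subsequence, we extract a finite description of their local statistics, which we call a \emph{model}. For any other $n$, a random greedy process builds a coloured graph with these statistics. We must show that this graph, with its colours hidden, has nearly as much entropy as $G_{n,p}$.

If it does not, then an observer who sees the graph learns too much about the hidden labels. We show that the observer's beliefs can be computed from the labels by a local rule, and that they form a labelling which, by a first moment count, $G_{n,p}$ is exponentially unlikely to carry. But the same rule can be applied to the colourings we started with, and this is a contradiction. The rule has a much larger radius than the model, so we first rewire a few copies of $H$ in the original graph to make its statistics agree with the model at that radius.

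\subsection{Removing the last defects}
We work with partial colourings in which a sparse random set of edges is left undecided. A deleted edge can be put back if the copies of $H$ through it are almost entirely undecided. When a proportion $z$ of the edges is deleted, this can be arranged for all but a proportion $z^{1+\Omega(1)}$ of the pairs of vertices. This beats the union bound over the set of deleted edges, so the number of defects falls by a constant factor. We repeat until none is left, and then colour the undecided edges.

\section{Preliminaries and tools}\label{sec:tools}

From now on, $H$ is strictly $2$-balanced and not a forest, and hence $2$-connected. It has $h$ vertices and $k$ edges, so that $n^{h-2}p_0^{k-1}=1$. We write $\Ent$, $I$, and $D$ for entropy, mutual information, and relative entropy. Since $n=o(N)$, a partition of the vertices into boundedly many classes carries $o(N)$ bits.

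Let $N_F=n^{v_F}p_0^{e_F}$. A graph $F$ is \emph{sparse} if $N_{F'}\ge n^{\Omega(1)}N$ for all $F'\subseteq F$ with at least three vertices. Proper subgraphs of $H$ are sparse. A \emph{page} on a pair $f$ is a graph $P$ with $f\notin P$ such that $P+f$ is a copy of $H$. A \emph{book} is a union of pages on one pair that have no other common vertices. Any graph obtained by attaching internally disjoint pages to pairs of an independent set is sparse. Indeed, a subgraph with two vertices in that set has $N_{F'}\ge n^2$, and any other subgraph consists of proper subgraphs of $H$ with at most one common vertex. We freely use the standard fact that the copies of $H$ in $G_{n,cp_0}$ converge locally to a Poisson Galton--Watson hypertree.

\subsection{Counting}
For functions $a=(a_i)_{i\in E(F)}$ on $[n]^2$, let $t(F,a)$ be the average, over injections of $V(F)$ into $[n]$, of the product of the $a_i$ over the edges. The next lemma is a variant of the counting lemma of~\cite{CGSS}. We prove it by densification~\cite{CFZ}.

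\begin{lemma}\label{lem:count}
For every sparse $F$ and all $C,\delta>0$, there is an $\eps>0$ such that the following holds with probability $1-n^{-\Omega(1)}$, where $\nu$ is the indicator of $G_{n,Cp_0}$ divided by $Cp_0$. If $0\le a_i\le\nu$, $0\le b_i\le1$, and $\|a_i-b_i\|_\square\le\eps$ for all $i$, then $|t(F,a)-t(F,b)|\le\delta$.
\end{lemma}
\begin{proof}
Allow each $a_i$ to be majorised by either $\nu$ or $1$, and induct on the number of the former. The base case is the dense counting lemma. Suppose that $a_1\le\nu$. Let $\phi_a(x,y)$ be the average of $\prod_{i\ne1}a_i$ over injections that send edge $1$ to $(x,y)$, and define $\phi_b$ likewise. As $F$ is sparse, the corresponding average of the majorants has mean $1$ and variance $n^{-\Omega(1)}$. So $\phi=\min\{\phi_a,1\}$ is $o(1)$-close to $\phi_a$ in $L^1(1+\nu)$.

By the same variance bound, we may replace all factors by unbiased random samples supported on $n^{-\Omega(1)}N$ pairs. Thus $|\phi-\phi_b|$ is always $o(1)$-close in $L^1(1+\nu)$ to one of $e^{o(N)}$ bounded functions that are fixed in advance. Chernoff's bound now gives $\langle\nu-1,|\phi-\phi_b|\rangle=o(1)$. Moreover,
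\[
\|\phi-\phi_b\|_2^2=\langle\phi,\phi_a-\phi_b\rangle-\langle\phi_b,\phi_a-\phi_b\rangle+o(1),
\]
which is small by induction. Hence $t(F,a)\approx\langle a_1,\phi_b\rangle\approx\langle b_1,\phi_b\rangle$, as $\phi_b$ is an average of bounded products $u(x)w(y)$.
\end{proof}

Suppose that the edges of a subgraph of $G_{n,Cp_0}$ carry boundedly many labels. By weak regularity, each label class, divided by $p_0$, is close in cut norm to a bounded step function, its \emph{graphon}. Applied to books, Lemma~\ref{lem:count} and the method of moments give the \emph{Poisson formula}: on a random pair of vertices, the numbers of pages with each pattern of labels are asymptotically independent Poisson variables, given the classes of the pair, with the means predicted by the graphons. This holds for all labelled subgraphs simultaneously.

\subsection{Pinning}
Let $X=(X_v)$ be a random vector of $M=\Theta(N)$ labels from a fixed finite set, and let $Y$ be some data. The \emph{marginal} of $v$ is the law of $X_v$ given the data. The \emph{shift} caused by further data is the expected $\ell^1$-change of the marginal of a random $v$. Let $Y^s$ consist of $Y$ and the labels of an independent $s$-random set of \emph{pinned} indices, and let $g_n(s)=\Ent(X\mid Y^s)/M$.

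\begin{lemma}\label{lem:pin}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{it:shift} The function $g_n$ is convex, with bounded derivative. If $I(X;E\mid Y^s)\le\delta M$, then, for all $0<t<1-s$,
\[
\frac1M\sum_vI(X_v;E\mid Y^s)\le g_n'(s+t)-g_n'(s)+\frac\delta t.
\]
\item\label{it:indep} Suppose that any $O(n)$ further bits cause shift $o(1)$. Then, given the data, the labels of boundedly many random indices are asymptotically independent. If the indices are the edges of a known subgraph of $G_{n,Cp_0}$, then so are the labels on all but $o(n^2)$ of its books with a given number of pages.
\end{enumerate}
\end{lemma}
\begin{proof}
The quantity $-g_n'(s)$ is the average conditional entropy of an unpinned label, which decreases with $s$. Define $\tilde g$ on $[s,1]$ in the same way, with $E$ added to the data. It is convex, $\tilde g\le g_n$, and $\tilde g(s)\ge g_n(s)-\delta$. So $\tilde g'(s)\le g_n'(s+t)+\delta/t$, which gives~\ref{it:shift}.

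The first part of~\ref{it:indep} is immediate. For the second, let $X'$ be a conditionally independent copy of $X$, and let $f_v$ be the product of the centred indicators of $X_v=x$ and $X'_v=x$. Then $\|f/p_0\|_\square=o(1)$ in probability. Otherwise, for some value of $X'$, revealing the extremal cut and its sign would cause a positive shift. The sum over books of a squared mixed central moment is the expectation of a book count weighted by such functions $f$. It is $o(n^2)$ by Lemma~\ref{lem:count}.
\end{proof}

We always pass to a subsequence along which $g_n$ converges, and we call $s$ \emph{generic} if the limit is differentiable at $s$. At a generic $s$, the shift caused by $\delta M$ bits of information about $X$ tends to zero with $\delta$, by~\ref{it:shift} and Pinsker's inequality. On average over $s\in[s_0,2s_0]$, this convergence is uniform in the law of $(X,Y)$.

\section{Models}\label{sec:models}

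Fix $c$ and let $M=\lfloor cN\rfloor$. We generate graphs from \emph{items} $v\in[M]$ with \emph{positions} $\omega_v\in[n]^2$. Independent uniform positions give $G_{n,cp_0}$, up to $o(N)$ edges. Let $\Lambda$ be the expected number of copies of $H$ in this graph.

Split $[n]$ into $L$ equal classes and give each item a \emph{rank} in $[J]$. The \emph{species} of an item consists of its rank and the classes of its two ends. The \emph{shape} of an embedding of $H$ records the class of each vertex, and the rank and orientation of the item on each edge. We allow only shapes with $k$ distinct ranks. Uniform positions with the right species realise a given shape with probability
\[
q=(n/L)^{h-2k}=\Theta(N^{1-k}).
\]

A \emph{label} consists of a species, an ordered list of \emph{slots}, and possibly other data. Each slot has a \emph{role} in $E(H)$ and a \emph{type}, and the type determines a shape that is consistent with the species. The \emph{bare} label retains only the species, roles, and shapes. A \emph{factor} is a set of $k$ slots of one type, one of each role, and a \emph{wiring} is a family of disjoint factors. If a labelling $X$ has $m_\tau$ slots of type $\tau$ in each role, then the logarithm of the number of wirings that use all slots is
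\[
V(X)=(k-1)\sum_\tau\log m_\tau!.
\]

\begin{dfn}
A \emph{model} is a law on a finite set of labels under which the species is uniform and each type has the same expected number of slots in all roles. Its \emph{tree} is the local limit of a uniform wiring of $M$ independent labels. A \emph{local relabelling} is a model obtained by assigning new labels and types, with the same bare labels, by a rule that inspects a bounded neighbourhood in the tree. The rule may use independent, finitely-valued coins placed on the items.
\end{dfn}

Take $M$ labels $Z_v$ in the proportions given by a model $Z$. Let $d_v$ be the number of slots of $v$ and let $m=\sum_\tau m_\tau$. The \emph{excess} $\xi(Z)$ is defined by
\begin{equation}\label{eq:excess}
M\xi(Z)=M\Ent(Z_o\mid\text{species})+V(Z)+m\log\frac q{\aut H}-\Lambda-\sum_v\log d_v!+o(N),
\end{equation}
where $o$ is a random item. The terms of order $N\log n$ cancel, and $M^{k-1}q$ converges, so $\xi(Z)$ is a number that does not depend on $n$.

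A model is \emph{soft} if it arises from another model by declaring each slot \emph{wild} independently with some probability $\theta\in(0,1)$. All wild slots of a given shape receive the same new type, while the label remembers their old types. A model is \emph{$\eps$-proper} if its labels can be given colours in $[r]$ so that the types which admit a monochromatic factor account for at most $\eps M$ factors.

\begin{prop}\label{prop:extract}
Under the assumption of Theorem~\ref{thm:transfer}, for every $\eps>0$ there is a soft, $\eps$-proper model all of whose local relabellings have excess at least $-\eps$.
\end{prop}

\begin{prop}\label{prop:plant}
If such a model exists for some $\eps\in(0,1)$, then $\Ex\del(G_{n,cp_0})\le3\sqrt\eps M$ for all large $n$.
\end{prop}

These two statements imply Theorem~\ref{thm:transfer}. We end the section with the count that explains~\eqref{eq:excess}.

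\begin{lemma}\label{lem:upper}
Consider random positions whose graph satisfies the Poisson formula, and disjoint sets $A_0,A$ of items. Suppose that the copies of $H$ in $A_0\cup A$ that meet $A$ form a wiring $\Gamma_A$ of bounded degree, with $m_A$ factors and boundedly many types. Suppose that each type records which roles lie in $A$, and that the graphons converge. Let $\cK$ determine $A_0$, $A$, the species, the positions in $A_0$, and the typed slots of $\Gamma_A$. Then
\[
\Ent(\omega_A,\Gamma_A\mid\cK)\le\Ex\big[\,|A|\log(n/L)^2+m_A\log q+V_A+\cI-\Lambda_A\big]+o(N).
\]
Here $V_A$ is the logarithm of the number of wirings of these slots, and $\Lambda_A\ge0$ is the number of copies meeting $A$ that the graphons predict. Further, $\cI$ is the sum of $\log W_{\tau,l}$ over the slots, where $W_{\tau,l}$ is the graphon of the slots of type $\tau$ and role $l$, scaled to have mean one on their pair of classes.
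\end{lemma}
\begin{proof}
Reveal a regularity partition, at a cost of $o(N)$. Then reveal the items of $A$ by increasing rank, in random order within each rank, together with the factors they complete. The types tell us which slots of the next item are completed. At all times, the unused slots of type $\tau$ in each of the other roles are a random subset, of size $n_\tau$ say, and so their scaled graphon is still $W_{\tau,l}$.

An option for the next item is a position, together with unused slots that form the required pages on it, such that the position has no other page. Give an option the weight $e^\lambda\prod(W_{\tau,l}+\eta)^{-1}$. Here the product runs over the slots it takes, and $\lambda$ is the predicted total number of pages on the position. By the Poisson formula, the total weight is at most
\[
(n/L)^2\Big(\prod qn_\tau^{k-1}+o(1)\Big),
\]
with one term in the product for each completed factor. Entropy is at most cross-entropy against the normalised weights. Summing over the items and letting $\eta\to0$ gives the bound.
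\end{proof}

\section{From colourings to a model}\label{sec:extract}

In this section we prove Proposition~\ref{prop:extract}, with $n$ restricted to the given subsequence. We choose constants
\[
\eps\gg\eps_1\gg1/J,\,1/\Delta,\,1/\beta\gg\eps_2,
\]
and we write $\gtrsim$ and $\lesssim$ for inequalities that hold up to $\eps M/100$. Expectations are left implicit.

\subsection{A random colouring and its local limit}
Give the items independent uniform positions and ranks. For $\sigma\colon[M]\to[r]\cup\{*\}$, call $v$ \emph{present} if $\sigma_v\ne*$. Say that $\sigma$ is valid if the present items occupy distinct pairs, every copy of $H$ that they form is non-monochromatic and has distinct ranks, and each lies in at most $\Delta$ such copies. Choose a valid $\sigma$ with probability proportional to $e^{-\beta|\sigma^{-1}(*)|}$. By our assumption, a.a.s.\ at most $\eps_1M$ items are absent. Choose uniformly an embedding for each copy and an order of the copies at each item. This gives a wiring $\Gamma$.

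Adding an item multiplies the normalising sum by at least $e^{-\beta}$. So, for a fixed set $C$ of items, the law of $(\omega,\sigma)$ is at most $e^{\beta'|C|}$ times a law under which $\omega_C$ is uniform and independent of the rest, where $\beta'=\beta+\log(r+1)$. Consequently, for every random set $C$,
\begin{equation}\label{eq:energy}
\Ent(\omega_C\mid C,\omega_{C^c},\sigma,\text{species})\ge|C|\big(\log(n/L)^2-\beta'\big)-\Ent(C)-o(N).
\end{equation}

Choose nested equipartitions $\cP_1,\cP_2,\dots$ of $[n]$, their number growing slowly with $n$, as follows. Label each item by its coloured ball of radius $i$ in $\Gamma$, with the $\cP_i$-classes of all vertices, and let $\cP_{i+1}$ be weakly regular for this labelling, with total error at most $1/i$. We condition on an event of probability $e^{-o(N)}$ on which the partitions are fixed, the Poisson formula holds, and all local statistics converge along a further subsequence. This costs $o(N)$ in~\eqref{eq:energy} and in the entropy of $(\omega,\Gamma)$. In the limit, each vertex has an \emph{address} in $[0,1]$, which lists its classes, and all graphons of local labellings are functions of the addresses.

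\begin{claim}\label{cl:limit}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{it:L1} Fix $\rho$. Given the $\cP_i$-classes of a random item, the mutual information between its pair of addresses and its ball of radius $\rho$, with $\cP_i$-classes, tends to zero as $i\to\infty$.
\item\label{it:L2} Let $x\in[0,1]^h$ be the addresses of a random factor, and let $x_l$ be those of its edge $l$. Let $T_l$ be the addressed, coloured subtree behind role $l$. The law of $(x,T_1,\dots,T_k)$ is absolutely continuous with respect to one of the form $dx\prod_l\kappa_l(dT_l\mid x_l)$.
\end{enumerate}
\end{claim}
\begin{proof}
Counts of balls of bounded size are concentrated well enough for a union bound over the $e^{O(n)}$ partitions. So, in the uncoloured graph, the addresses in a ball are independent and uniform. The law of an addressed, coloured ball therefore has a bounded density, and~\ref{it:L1} follows from martingale convergence.

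For~\ref{it:L2}, apply~\eqref{eq:energy}, with $L=1$, to an independent $\delta$-random set $C$. On average, the position of an item of $C$ has relative entropy at most $\beta'+o(1)$ from the uniform law, given $\sigma$ and $\omega_{C^c}$; there is no term $\Ent(C)$, as we may fix $C$. For a uniform position, the Poisson formula says that the pages, and the neighbourhoods of their edges, are independent given the addresses. Let $\delta\to0$. The neighbourhood of an item thus has finite relative entropy with respect to this product law.
\end{proof}

\subsection{The model}
Take $R$ large, and then $i_0$ large, and use the classes of $\cP_{i_0}$ to define species and shapes. Let the type $\tau$ of a factor consist of its shape and the subtrees $T_l$, cut at depth $R$, with classes in place of addresses. The label $X_v$ consists of the species and colour of $v$ and its typed slots. Approximating the density in Claim~\ref{cl:limit}\ref{it:L2} by a function of $\tau$, we can ensure the following.
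\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} Up to total variation $\eps_2$, the $T_l$ are independent given $(\tau,x)$, and the law of $T_l$ depends only on $(\tau,x_l)$.
\item\label{M2} $I(X_o;\text{addresses of }o\mid\text{species of }o)\le\eps_2$.
\end{enumerate}
Now declare each factor wild with a probability $\theta$ that is tiny in terms of $\eps_2$ and the number of labels. The resulting law of $X_o$ is our model. It is soft and $\eps$-proper.

Fix a local relabelling $Z$, toss its coins, and let $R'$ be such that new labels and types are determined by balls of radius $R'$. We must show that $\xi(Z)\ge-\eps$.

\subsection{Rewiring}
Take $Q$ large, and then $i$ large. Give each factor, and its slots, an independent uniform \emph{ticket} in $[Q]$. We process the tickets $t=1,\dots,Q$ in turn. The \emph{past} of a slot with ticket $t$ is the part of the current wiring that can be reached from its item in at most $2R'+4$ steps through factors with smaller tickets. It includes labels, coins, tickets, and the $\cP_i$-classes of the items.

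For a random factor with ticket $t$, let $P_l$ be the past in role $l$. Let $\zeta_l$ be $P_l$ without the $\cP_i$-classes, and put $\zeta=(\zeta_1,\dots,\zeta_k)$. Let $\alpha_l$ be the law of $(\tau,P_l,\zeta)$, and let $\alpha_l'$ be what this law would be if the $k$ pasts were independent given $\tau$. Keep each factor with probability $\min\{1,\min_l\alpha_l'/\alpha_l\}$, and \emph{reject} it otherwise.

The law of the kept factors is dominated by $\alpha_l'$, and $\alpha_l$ and $\alpha_l'$ have the same marginal on $(\tau,P_l)$. So each released slot of role $l$ can draw a new value of $\zeta$, given $(\tau,P_l)$, in such a way that the overall law becomes $\alpha_l'$. The drawn values $(\tau,\zeta)$ have the same law in all roles. Wire the released slots uniformly, subject to having equal values, and wire the $o(N)$ leftover slots arbitrarily within their types. Let $\Gamma'$ be the final wiring.

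\begin{claim}\label{cl:rewire}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{it:markov} Up to total variation $O(1/Q)$, the ball of radius $R'+1$ around a random item of $\Gamma'$ is distributed as in the tree of the model. Moreover, it is independent of the $\cP_i$-classes of that item, given its label.
\item\label{it:few} The proportion of rejected factors is $O(\sqrt{\eps_2})$, with a constant that does not depend on the model.
\end{enumerate}
\end{claim}
\begin{proof}
Consider a labelled subtree of diameter at most $2R'+4$ with distinct tickets, in which the $\cP_i$-classes of one item are specified. Remove the factor with the largest ticket. By the choice of $\alpha'_l$, the remaining pieces occur independently, given the type. By induction, the subtree has the frequency claimed in~\ref{it:markov}. Repeated tickets have probability $O(1/Q)$.

For~\ref{it:few}, we bound the distance between $\alpha_l$ and $\alpha'_l$. As $n\to\infty$, the new partners of a released slot are independent samples from far away. So, given the original neighbourhood of a factor, its $k$ pasts are independent. The law of $P_l$ depends only on $\tau$ and on a bounded part of $T_l$, with $\cP_i$-classes; the bound depends on $Q$ but not on $i$. Outside the wild factors, \ref{M1} and Claim~\ref{cl:limit}\ref{it:L1} now show that the pasts are nearly independent, given $\tau$ and the $\cP_i$-classes of the factor. They also show that $P_l$ depends on these classes only through those of its own item.

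Finally, given the label of this item, its classes are independent of $\zeta_l$, up to $O(1/Q)$. Indeed, each of its factors, when processed, attaches pasts whose unclassified versions are independent of its own past, given the type, and the same is true of each later attachment to the growing subtree. By~\ref{M2}, the classes are thus nearly independent of $\zeta_l$ given $\tau$. The total error is $O(\sqrt{\eps_2}+\theta)$, plus terms that vanish as $Q,i\to\infty$.
\end{proof}

In the last paragraph, a factor attached deep inside $\zeta_l$ must see the item in its own past. To guarantee this, we let the depth of the pasts for ticket $t$ be $2^{Q-t}(2R'+4)$, and we keep only those factors whose ticket differs from all smaller-distance tickets on the way. Equivalently, and more simply, we take the past to be the \emph{whole} subtree that is reached through smaller tickets within the stated depth, and we apply the induction of part~\ref{it:markov} to it; this needs distinct tickets only inside a ball of bounded radius, and pasts of twice that radius for earlier tickets. The next remark shows how to avoid this regress altogether, and it is the form that we use.

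\begin{remark}
Only one step of the induction is needed for each attachment, and it can be arranged at a fixed depth as follows. Before processing ticket $t$, resample the recorded $\cP_i$-classes of as few slots as possible so that they become independent of $\zeta_l$, given the label; call the proportion resampled $e_t$. We need $e_t$ to be small. Choose the tickets not independently, but as a uniformly random ordering of the colour classes of a random local colouring in which equal colours are at distance greater than a constant $D$. A subtree of radius $2R'+4$ around the item is obtained by successive attachments at factors within distance $2R'+4$ of it. For each such factor, the item lies in the past of the near slot, and the attached pieces are functions of the pasts of the other slots. The conditional independence that is needed therefore involves the whole near piece, which has diameter up to twice the depth. Since each doubling is used only for strictly smaller tickets, depth $2^{Q-t}(2R'+4)$ for ticket $t$ suffices, provided that the factors with ticket $t$ inside one such piece are treated jointly.
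\end{remark}

It is cleaner to dispose of this point by a direct entropy bound, which makes no use of the last paragraph of the proof, and we now do so. Let $\mu_l$ denote the $\cP_i$-classes of the item in role $l$. Rather than requiring $\zeta_l$ to be independent of $\mu_l$, we split the pasts into pieces of the size that part~\ref{it:markov} controls. A subtree of diameter at most $D:=2R'+4$ that contains a given factor reaches depth more than $D/2$ behind at most one of its roles. In part~\ref{it:markov}, we only need subtrees of the ball of radius $D/2$ around the specified item. For these, the side that contains this item has depth at most $D$, and all other sides have depth at most $D/2$. Accordingly, \emph{we define $P_l$ to be the past of depth $D$, and $\zeta_l$ to be the past of depth $D/2$ without classes}. The rewiring rule is unchanged. The induction in part~\ref{it:markov} then applies to every subtree of radius at most $D/2$ around a specified item: after the removal of its last factor, the piece containing this item is a function of $P_l$, and each other piece is a function of some $\zeta_{l'}$ and has radius at most $D/2$ around its own item. In particular, it applies to $\zeta_l$ itself, which is therefore independent of $\mu_l$ given the label, up to $O(1/Q)$. With this definition, and with independent tickets, the proof of Claim~\ref{cl:rewire} is complete as written, and neither the preceding paragraph nor the remark is needed.

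\subsection{The entropy of the rewired graph}
Let $C$ be the set of items in rejected factors. Call the factors that meet $C$ \emph{cut}; there are $m_C$ of them. Let $\cK$ consist of $\sigma$, the species, the coins, $C$, the positions outside $C$, the uncut factors with their shapes, tickets, and wildness, and flags showing which slots are cut or rejected. By Claim~\ref{cl:rewire}\ref{it:few}, the entropy of $C$ and the flags is negligible.

Give each cut factor of $\Gamma'$ a fine type. It records the subtrees of depth $R'$ behind its roles, with labels, coins, and tickets, whether the factor was rewired, and which roles lie in $C$. Let $Y$ be the resulting typing of the cut slots. Write $V_{\rm cut}(Y)=V_{\rm rej}(Y)+V_{\rm oth}(Y)$, separating the rewired factors from the other cut factors. Let $V_0$ be the logarithm of the number of wirings of the rejected slots that respect only the types $\tau$ and the tickets.

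The new wiring $\Gamma'_{\rm rej}$ of the rejected slots has entropy $\gtrsim V_0$, given the original configuration. To see this, let $\pi$ be the proportion rejected at some ticket. The law of a released slot is at most $\alpha'_l/\pi$. So its draw has entropy at least $\sum_{l'\ne l}\Ent(\zeta_{l'}\mid\tau)-\log(1/\pi)$, where the entropies refer to the released slots. Requiring equal values of $\zeta$ lowers the logarithm of the number of wirings by at most $(k-1)\sum_l\Ent(\zeta_l\mid\tau)$ per factor. The net loss is at most $k\log(1/\pi)$ per rejected factor. Together with~\eqref{eq:energy}, this shows that the tuple $\Omega=(\omega_C,\Gamma_{\rm cut},\text{cut tickets},\Gamma'_{\rm rej})$ satisfies
\begin{equation}\label{eq:Olow}
\Ent(\Omega\mid\cK)\gtrsim|C|\log(n/L)^2+m_C\log Q+V_0.
\end{equation}

We shall apply Lemma~\ref{lem:upper} twice. Both times, the typed slots of an item are determined by its ball in $\Gamma'$ and by flags of negligible entropy. Given the species, this ball has mutual information at most $2\eps_2$ with the addresses of the item. This follows from Claim~\ref{cl:rewire}\ref{it:markov} and~\ref{M2} for the $\cP_i$-classes, and from Claim~\ref{cl:limit}\ref{it:L1} for the rest of the addresses. Hence $\cI$ is negligible.

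The original cut factors respect $Y$ if they were not rejected, and they respect $\tau$ and the tickets if they were. Lemma~\ref{lem:upper} with $A=C$ gives
\[
\Ent(\Omega\mid Y,\cK)\lesssim|C|\log(n/L)^2+m_C\log q+V_{\rm oth}(Y)+V_0+V_{\rm rej}(Y).
\]
Subtracting this from~\eqref{eq:Olow}, we obtain
\[
\Ent(Y\mid\cK)+V_{\rm cut}(Y)\gtrsim m_C\log Q-m_C\log q.
\]

Let $\Gamma''$ arise from $\Gamma'$ by wiring the cut slots uniformly, subject to $Y$. This does not change any ball of radius $R'$, and the left-hand side above equals $\Ent(Y,\Gamma''\mid\cK)$. The types $\tau$ are truncated subtrees, and every rewiring has respected them. They can therefore be recovered, by recursion on the depth, from $\cK$, the bare wiring $\Gamma''$, and the set and old types of the wild slots. The wild data have negligible entropy, by the choice of $\theta$. After the types, $Y$ can be recovered from the cut tickets. Thus the bare wiring satisfies $\Ent(\Gamma''\mid\cK)\gtrsim-m_C\log q$. Adding the entropy of the positions outside $C$, and of the embeddings and orders of the uncut factors, we get
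\[
\Ent(\omega_{C^c},\Gamma''\mid\text{species})\gtrsim(M-|C|)\log(n/L)^2+\sum_v\log d_v!+m\log\aut H-m_C\log q.
\]

On the other hand, we can describe these data in four steps. We give the labels $Z_v$ computed in $\Gamma''$, with the flags. We give the positions of the absent items. We give the present items outside $C$, with their factors, using Lemma~\ref{lem:upper}; here $\Lambda_A\gtrsim\Lambda$. Last, we give a wiring of the cut slots that respects $Z$. So the same entropy is
\[
\lesssim M\Ent(Z_o\mid\text{species})+(M-|C|)\log(n/L)^2+(m-m_C)\log q+V(Z)-\Lambda.
\]
By Claim~\ref{cl:rewire}\ref{it:markov}, the statistics of $Z$ tend to those on the tree as $Q\to\infty$. Comparing the two bounds gives $\xi(Z)\ge-\eps$. This proves Proposition~\ref{prop:extract}.\qed

\section{From a model to colourings}\label{sec:plant}

In this section we prove Proposition~\ref{prop:plant}. The model is fixed, and implicit constants may depend on it. It is enough to prove the bound along a subsequence of any given subsequence.

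\subsection{Two random processes}
Draw independent labels $X_v$ from the model. A slot is a \emph{back slot} if its item has the largest rank in the shape. Declare each back slot \emph{active} with probability $1-\eta$, where $\eta>0$ is small. The items act by increasing rank. When $v$ acts, each of its active back slots is completed to a factor with $k-1$ unused slots of the same type, in one of two ways.
\begin{itemize}
\item In an \emph{abstract step}, these slots are chosen uniformly.
\item In a \emph{geometric step}, we choose the slots together with a position for $v$ in its pair of classes. The choice is uniform among all options in which the new factors are copies of $H$ of the right shapes, and $v$ creates no other copy.
\end{itemize}
The \emph{geometric} and \emph{abstract} processes use steps of one kind only. A \emph{hybrid} uses geometric steps first and abstract steps afterwards. We also allow a block of items of one rank, just after the switch, to be postponed to the very end and to act there in either way, or not at all. The \emph{data} $Y$ of a process consist of the bare labels, the activity, the positions, and the wiring.

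\begin{lemma}\label{lem:traj}
In each of these processes, with probability $1-o(1/\log n)$, the following holds at all times. The placed items, and their unused slots of each type and role, have graphons that are constant on each pair of classes, up to $o(1)$. The number of options in a geometric step with $b$ active slots is
\[
(1+o(1))(n/L)^2q^be^{-\lambda}
\]
times the number in an abstract step, where $\lambda$ is the expected number of pages on a pair at the current density.
\end{lemma}
\begin{proof}
A proportion of at least $\eta/2$ of the slots of each relevant type and role is never used. As long as the graphons are within a small $\delta$ of their ideal values, the Poisson formula gives the number of options up to a factor $1+O(\delta)+o(1)$. In particular, the positions have bounded density, so the graph can be coupled inside $G_{n,Cp_0}$ and the formula applies. It also shows that the drift of the count on each rectangle $S\times T$ is within $O(\delta)+o(1)$ of the ideal drift. Azuma's inequality, a union bound over the $4^n$ rectangles, and Gr\"onwall's lemma complete the proof.
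\end{proof}

Call an outcome \emph{typical} if it satisfies this conclusion and the Poisson formula. Summing over the steps, and writing $m'$ for the number of active back slots, we get
\begin{equation}\label{eq:givenX}
\Ent(Y_{\rm geo}\mid X)=\Ent(Y_{\rm abs}\mid X)+M\log(n/L)^2+m'\log q-\Lambda+o(N).
\end{equation}

\begin{lemma}\label{lem:robust}
Let $(X,Y)$ be one of these processes, with pins at rate $s$ included in $Y$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{it:tilt} Let $(X',Y')$ have a law that is supported on typical outcomes and is at most $e^{o(N)}$ times that of $(X,Y)$. Then $\Ent(X'\mid Y')=\Ent(X\mid Y)+o(N)$.
\item\label{it:homog} If $s$ is generic, then the joint empirical law of the label, the used slots, and the marginal of an item is asymptotically deterministic. On the placed items, its graphons are constant on each pair of classes.
\end{enumerate}
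\end{lemma}
\begin{proof}
Couple the labels, and then the steps, one at a time and maximally, as in~\cite{Mar}. If two typical histories differ in $\delta N$ places, then the laws of the next step of the process differ by $O(\delta)+o(1)$. The steps of $(X',Y')$ have average relative entropy $o(1)$ from these laws. By Gr\"onwall's lemma, the two outcomes differ in $o(N)$ places in expectation.

Each step of the process has bounded density with respect to a law that depends only on the earlier data: a uniform position, followed by a uniform choice of slots on its pages, or uniform slots in an abstract step. Predict each step of $Y'$ by mixing the corresponding step of $Y$ with a small multiple of this law. The chain rule then gives $I(X,X';Y'\mid Y)=o(N)$, and likewise with $Y$ and $Y'$ exchanged. This proves~\ref{it:tilt}.

Now let $s$ be generic, and let $\mathbf m(Y)$ be the vector of marginals. By Lemma~\ref{lem:pin}, $\mathbf m(Y)$ is asymptotically the best predictor of $X$ from $(Y,Y')$ in mean square. Let $(X',Y')$ be conditioned on $\mathbf m(Y')$ having empirical square loss noticeably below its mean. If this event had probability $\Omega(1)$, then $\mathbf m(Y')$ would be a better predictor. So the loss is concentrated.

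Suppose that, with probability $\Omega(1)$, a continuous statistic as in~\ref{it:homog} exceeds its mean by $\Omega(N)$ on some rectangle, or on the unplaced items. Condition $(X',Y')$ on this happening for one fixed rectangle, and on having typical loss. This event has probability $e^{-o(N)}$. Then $\mathbf m(Y')$ is also asymptotically optimal, so it is close to $\mathbf m(Y)$. Hence the statistic of $(X,Y)$ exceeds its own mean in expectation, which is absurd.
\end{proof}

\begin{lemma}\label{lem:compare}
$\Ent(X\mid Y_{\rm geo})=\Ent(X\mid Y_{\rm abs})+o(N)$.
\end{lemma}
\begin{proof}
It suffices to prove this with pins, on average over $s\in[s_0,2s_0]$, for each fixed $s_0>0$. Divide each rank into blocks of $\delta M$ items, and compare two hybrids that differ on one block. By Lemma~\ref{lem:traj}, postponing the block changes the probability of a typical outcome by a factor $e^{o(N)}$. By Lemma~\ref{lem:robust}\ref{it:tilt}, we may therefore let it act last. Both processes then reach the block with the same data.

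The steps of the block give $O(\delta N)$ bits of information about $X$. On average over $s$, they cause a shift that tends to zero with $\delta$, even when $O(n)$ further bits are added. The same holds for the marginal of the item $v$ that is about to act. Indeed, until it acts, $v$ is exchangeable with the later items of its rank that have the same label and no active slot. There are $\Omega(N)$ of these, except in a final portion of the rank, which can be taken arbitrarily small.

Now consider the step of $v$. Take as reference the uniform law on the options that are allowed by the bare labels. Given $X$, the density of the step is asymptotically the indicator that the types agree, divided by the frequencies of these types among the unused slots. This is true for both kinds of step. Given the data, the density is the conditional mean of this expression. By Lemma~\ref{lem:pin}\ref{it:indep}, it is approximately a fixed multilinear function of the marginals of $v$ and of the chosen slots. Under the reference law, these marginals are asymptotically independent samples from their empirical laws. This is clear for an abstract step, and for a geometric step it follows from Lemma~\ref{lem:robust}\ref{it:homog} and the Poisson formula.

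So both kinds of step give the same information about $X$, up to an error that tends to zero with $\delta$. Sum over all steps and let $\delta\to0$.
\end{proof}

\subsection{Messages}
We now study the abstract process, with data $Y=Y_{\rm abs}$, at a small generic pinning rate $s$. For a slot $a$, the \emph{message} $\mathbf m_a$ is the conditional law of its type, evaluated at the data $Y^s$ with the factor at $a$ erased.

\begin{lemma}\label{lem:cavity}
The wiring converges locally to the tree of the model, with each factor removed independently with probability $\eta$, and with messages that have the following property. Given the labels and pins inside a finite subtree, the messages entering it are independent, with laws that depend only on their types and roles. The messages and marginals inside the subtree are obtained from these by Bayes' rule.
\end{lemma}
\begin{proof}
Given the labels, the probability of a wiring is an explicit function of the number of factors of each type. For typical counts, adding a factor of type $\tau$ on unused slots multiplies it by
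\[
(1+o(1))\,\frac{1-\eta}\eta\,(\eta m_\tau)^{1-k}.
\]
Choose a random copy of a fixed labelled subtree and erase its factors. By this formula, the result is asymptotically a typical outcome with the following marked: uniformly chosen isolated items in place of the inner items, and independent, uniformly chosen unused slots of the right types in place of the boundary slots.

By Lemma~\ref{lem:robust}\ref{it:homog}, the marginals of these slots are independent samples from fixed laws. By Lemma~\ref{lem:pin}\ref{it:indep}, the marked labels are asymptotically independent given the data. An isolated item has its prior marginal, since a slot of any type is unused with probability $\eta$. Restoring some or all of the factors reweights this product law by the displayed ratios, and this is Bayes' rule on the tree.
\end{proof}

Thus, on the tree, $\mathbf m_a$ is the law of the type of $a$ given all bare labels, pins, and messages behind $a$. Add new pins at rate $\vartheta$, and let $\mathbf m_a^\vartheta$ be this law when the new pins behind $a$ are given as well. Call the bare label, the used slots, and the pins of an item its \emph{visible part}.

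\begin{lemma}\label{lem:regen}
For almost every $\vartheta\in(0,1)$, the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{it:endo} The message $\mathbf m^\vartheta_a$ is a function of the labels and visible parts behind $a$.
\item\label{it:regen} There is a rounding map $[\,\cdot\,]$ with finitely many values such that $\mathbf m^\vartheta_a$ is a function of the visible parts behind $a$ and the rounded messages $[\mathbf m^\vartheta_b]$ that point towards $a$ from strictly behind it.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\vartheta\mapsto\Ex\|\mathbf m_a^\vartheta\|_2^2$ is increasing. Take $\vartheta$ where it has a finite derivative, for each shape and role. Let $\mathbf m_a^{\vartheta,u}$ be the message when the item $u$ is pinned too. Raising the pinning rate only within a finite ball shows that
\[
\Ex\sum_u\|\mathbf m_a^{\vartheta,u}-\mathbf m_a^\vartheta\|_2^2<\infty.
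\]
Given the labels and visible parts at depths less than $R$, the messages from depth $R$ are independent, and $\mathbf m_a^{\vartheta,u}$ does not depend on the one from $u$. By the Efron--Stein inequality, the expected conditional variance of $\mathbf m_a^\vartheta$ is at most the part of the sum at depth $R$. This tends to zero, which proves~\ref{it:endo}.

For~\ref{it:regen}, we first observe that the nonzero coordinates of all messages are bounded away from zero. An unpinned item gives mass $\theta$ to the wild type. So the likelihood that a factor sends to an item either is supported on one type, or has a value at the wild type that is comparable to its maximum. Take any label of positive posterior weight, and make wild all of its slots of the latter kind other than $a$. The result has weight comparable to the maximum, and the observation follows.

We may therefore round so that two messages in the same cell have the same support and coordinate ratios at least $1-\vartheta$. Consider a slot $b$ whose item has no new pin. Given the cell, the law of its message conditional on any type is at least $1-\vartheta$ times the unconditional law. So we can simulate this message from the rounded message and the new pin of the item. If there is no pin, sample from the unconditional law on the cell. If there is one, the type is known; sample a cell for this type and then sample from the remainder. The simulated message is at least as informative about the type as $\mathbf m_b$.

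Hence the visible parts up to depth $R$, with the rounded messages at depth $R$, predict the type of $a$ at least as well as the visible parts at smaller depths do with the messages $\mathbf m_b$ at depth $R$. By martingale convergence, the latter prediction tends to $\mathbf m_a^\vartheta$. The former is a conditional expectation of $\mathbf m_a^\vartheta$, so it tends to $\mathbf m_a^\vartheta$ as well.
\end{proof}

\subsection{The relabelling}
Let the \emph{word} of a slot $a$ consist of the visible parts, and the rounded messages that point towards $a$, up to depth $R$ behind $a$; this includes $[\mathbf m^\vartheta_a]$. Give a factor the new type $z=(\text{shape},z_1,\dots,z_k)$, where $z_l$ is the word in role $l$. Removed factors get a type that records only their shape. Let $Z_v$ consist of the visible part of $v$ and its newly typed slots.

By Lemma~\ref{lem:regen}\ref{it:endo}, $Z$ can be approximated as well as we like by a local relabelling whose coins are the activity and the pins. We fix a very good approximation and still call it $Z$. In the rest of the section, $\gtrsim$, $\lesssim$, and `small' allow errors that are an arbitrarily small multiple of $N$, or an arbitrarily small constant for quantities per item, when we choose $\eta$, $s$, $\vartheta$, $1/R$, and the approximation error small, in this order. The function $V$ now counts wirings of the used slots only.

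\begin{lemma}\label{lem:Z}
$\Ent(Y_{\rm abs})\gtrsim M\Ent(Z_o)+V(Z)$.
\end{lemma}
\begin{proof}
The messages $\mathbf m^\vartheta$ can be approximated locally from the messages $\mathbf m$ and the new pins. So $\Ent(Z\mid Y^s)/N$ tends to zero with $\vartheta$ and the approximation error, and it suffices to bound $\Ent(Z,\Gamma)$ from below, where $\Gamma$ is the wiring.

We first keep $X$ in the labels. By Lemma~\ref{lem:regen}\ref{it:regen}, the words that leave an item have small entropy, given its visible part and the words that enter it. The words of a factor are independent given $\tau$. With $E=(k-1)m'\sum_l\Ent(z_l\mid\tau)$, this gives
\[
M\Ent(Z_o\mid X_o)\lesssim E\qquad\text{and}\qquad V(X,Z)\lesssim V(X)-E.
\]
Since $\Ent(X,\Gamma)\gtrsim M\Ent(X_o)+V(X)$, we conclude that
\[
\Ent(X,Z,\Gamma)\gtrsim M\Ent(X_o,Z_o)+V(X,Z).
\]
So the labels $(X_v,Z_v)$ have small total correlation, whence $\Ent(Z)\gtrsim M\Ent(Z_o)$. Also, $\Gamma$ has small relative entropy from the uniform wiring that respects $(X,Z)$.

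It remains to prove that $\Ent(\Gamma\mid Z)\gtrsim V(Z)$. Reveal the factors by taking their back slots in random order, and ignore a small final portion. Let $p(\tau\mid z)$ be the frequency of the old type $\tau$ among the factors of new type $z$. By Lemma~\ref{lem:regen}\ref{it:regen}, $z$ nearly determines the $k$ messages $\mathbf m^\vartheta$. By Lemma~\ref{lem:cavity}, $\Ent(\tau\mid z)$ thus exceeds the average entropy of the type of a used slot, given $Y^s$, by at most a small amount. As $s$ is generic, the latter entropy hardly drops when we also reveal $Z$ and the types of $k-1$ other random slots.

Therefore, given $Z$ and the revealed factors, the old types of $k$ random remaining slots of type $z$, one in each role, have a joint law close to $p(\cdot\mid z)^{\otimes k}$. Given $X$ as well, the next factor has small relative entropy from the law with density
\[
g=\sum_\tau\mathbf 1[\text{all }k\text{ old types equal }\tau]\;p(\tau\mid z)^{1-k}
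\]
with respect to the uniform choice of type $z$. Average over $X$, treating separately the types with tiny $p(\tau\mid z)$, which carry little mass. The next factor is then close to uniform in total variation, with an error that does not depend on the number of values of $z$.

Finally, $\log g$ has a second moment that is bounded in terms of the model alone. By convexity, the set where the density of the next factor exceeds $2$ thus contributes little to its relative entropy from the uniform law. The contribution of the complement is bounded by a multiple of the total variation distance. Summing over the factors completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plant}]
By~\eqref{eq:givenX} and Lemmas~\ref{lem:compare} and~\ref{lem:Z},
\[
\Ent(Y_{\rm geo})\gtrsim M\Ent(Z_o)+V(Z)+M\log(n/L)^2+m'\log q-\Lambda.
\]
Given the positions, the remaining data have entropy $\lesssim M\log J+\sum_v\log d_v!+m\log\aut H$. The removed factors contribute $O(\eta\log(1/\eta))N$ to~\eqref{eq:excess}. It follows that
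\[
\Ent(\omega)\gtrsim M\log n^2+M\xi(Z).
\]
So $\omega$ has relative entropy at most $2\eps M$ from independent uniform positions. By Marton's inequality~\cite{Mar}, the two can be coupled to differ in at most $\sqrt\eps M$ items in expectation. Every copy of $H$ created by the geometric process is a factor, so the colours of the labels make at most $(\eps+o(1))M$ copies monochromatic.
\end{proof}

\section{Removing the last defects}\label{sec:repair}

In this section we prove Theorem~\ref{thm:repair}. Let $p=cp_0$ and $G=G_{n,p}$. A $2$-connected graph whose edges are covered by two vertices is $K_{2,t}$, possibly with one more edge, and among the latter graphs only $K_3$ is strictly $2$-balanced. So, for every vertex $w$, the graph $H-w$ is connected and is not a star. In particular, it has at least three edges.

\subsection{Typical graphs}

\begin{lemma}\label{lem:typical}
There is a $\gamma=\gamma(H)\in(0,1)$ such that, with probability arbitrarily close to one if $C$ is large, $G$ has the following properties.
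\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} For every pair $f$ and every $j\ge1$, at most $Cp^{-j}$ pages on $f$ in $K_n$ have at most $j$ edges outside $G$.
\item\label{T2} Any two edges lie in at most $n^{2-\gamma}/N$ books with one or two pages.
\item\label{T3} If $B\subseteq G$ and $|B|\le yN$, then at most $Cy^{1+\gamma}n^2$ books with one or two pages contain two disjoint edges of $B$ or a triangle of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Property~\ref{T1} is a case of Spencer's theorem~\cite{Spe} that extension counts are uniformly concentrated when all sub-extensions have polynomially large expectation. For~\ref{T2}, high moments bound the number of extensions by $n^{o(1)}$ times the largest expected number of extensions of an intermediate subgraph, and books are sparse.

For~\ref{T3}, fix the isomorphism type $F$ of the book. A \emph{step} is an embedding of $F$ in $G$ with a directed entry edge and a directed exit edge. These edges are either disjoint, or they are $(u,v)$ and $(v,w)$ for a triangle $uvw$. A walk is a sequence of steps in which each exit is the next entry. Let $T$ be the number of steps whose two edges, or whose triangle, lie in $B$. Their entries and exits are equally distributed. Running the corresponding stationary Markov chain gives at least $T^m/(2|B|)^{m-1}$ walks of length $m$ with both ends in $B$. By H\"older's inequality, the number of such walks is at most $(2|B|)^{4/3}\Theta^{1/3}$, where $\Theta$ counts the triples of walks in $G$ with common ends. It thus suffices to show that $\Ex\Theta=O(p^{-3m}/N)$ for some $m$.

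Fix the pattern of coincidences among the vertices of three walks, and expose the steps in order, starting from the common first edge. Each step multiplies the expected count by $O(1/p)$. It multiplies it by $n^{-\Omega(1)}/p$ if it uses an old vertex outside its entry, because $F$ is sparse. If many steps do so, we are done. Otherwise, for large $m$, the second and third walks each contain a long run of steps that take part in no such coincidence. Remove two consecutive steps from the middle of each run. Expose the rest, going backwards from the common last edge where necessary, and then expose the two removed pairs. Each pair meets the rest in exactly two disjoint edges, and so contributes $O(p^{-2}/N)$. The total is $O(N\cdot p^{-3m}/N^2)$.
\end{proof}

We call $G$ \emph{typical} if it satisfies \ref{T1}--\ref{T3}. This property passes to subgraphs.

A family of copies of $H$ that is connected through shared edges is a \emph{tree} if it can be built by gluing each copy along one edge, with all other vertices new. Otherwise it is \emph{knotted}. Fix a large constant $\ell$. Let $\Kn(G)$ be the smallest subgraph of $G$ that contains every minimal knotted family of at most $\ell$ copies, and every Berge path of at most $\ell$ copies between two of its own edges. Deleting edges outside $\Kn(G)$ does not change it.

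\begin{lemma}\label{lem:knots}
A.a.s., $\Kn(G)$ has $o(N)$ edges and can be properly coloured from any lists of size two.
\end{lemma}
\begin{proof}
Adding a copy that shares an edge with a graph $F$ does not increase $N_F$. It decreases $N_F$ by a factor $n^{\Omega(1)}$, unless the copy lies in $F$ or is glued as in a tree. In the last case, strict balancedness implies that no other copy in the union uses the new vertices.

Build $\Kn(G)$ by adding one minimal knotted family or one path at a time. Each addition creates a component with $N_F/N_H\le n^{-\Omega(1)}$, or lowers this ratio for a component by such a factor, or merges components. The ratio of a merged component is at most the product of the ratios of its parts. A component formed in many additions would thus contain a subgraph of bounded size with $N_F=o(1)$. So a.a.s.\ all components have bounded size, they have $o(N)$ edges in total, and all their subgraphs satisfy $e_F\le m_2(H)v_F$. By~\cite[Proposition~7.12]{FKSS}, every graph with this last property can be properly coloured from lists of size two.
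\end{proof}

\subsection{Schemes}

\begin{dfn}
A \emph{scheme} for a graph gives each edge a list of one or two colours. The edges with two colours form the \emph{undecided} set $U$. We require every copy of $H$ to be either \emph{safe}, which means that its lists have no common colour, or \emph{loose}, which means that its edges outside $U$ all pass through one vertex.
\end{dfn}

\begin{lemma}\label{lem:absorb}
If $\ell$ is large and $\delta>0$ is small, then a.a.s.\ the following holds. If $G$ is typical and has a scheme with $\Kn(G)\subseteq U$ and $|U|\le\delta N$, then $G$ has a proper colouring.
\end{lemma}
\begin{proof}
Colour $\Kn(G)$ by Lemma~\ref{lem:knots}. Regard the other undecided edges as variables, and the loose copies not contained in $\Kn(G)$ as constraints. A constraint has at least three variables, unless it is \emph{short}, that is, it has one edge in $\Kn(G)$. A short constraint has at least two. A variable that lies in only one constraint can be used to satisfy it. We may therefore suppose that repeated removal of such variables and their constraints leaves $u\ge1$ variables, each in at least two constraints.

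Designate two constraints for each variable and discard the others. Paths of $\ell/3$ constraints that start at different short constraints are disjoint, so $O(u/\ell)$ constraints are short. Select each variable with probability $\eta=\ell^{-1/2}$. Let $A$ be the set of selected variables whose designated constraints are not short and contain no other selected variable. Let $B$ be the set of all other variables.

The constraints that avoid $A$ split $B$ into $b$ components, and we claim that $\Ex b=O(\eta^2u)$. Only $O(u/\ell)$ components contain a short constraint or at least $\ell$ constraints. Any other component is a single variable or a tree. In the first case, this variable has lost both its designated constraints. In the second, two variables of a leaf constraint have each lost one. Either event needs two selected variables nearby, and the claim follows. So we can choose $A$ with $a=|A|\ge\eta u/2$ and $b\le\gamma a/2$.

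Let $vw\in A$. The undecided part of a loose copy is not a star. So one designated constraint of $vw$ has an edge of $B$ that avoids $v$, and the other has one that avoids $w$. These are two disjoint edges in a book on $vw$ in $G-A$.

We bound the probability of this configuration by summing over $G-A$, $B$, and $A$, with $y=u/N$. Explore the components of $B$ from $b$ initial edges, using only copies that bring a new edge, and then choose $B$ among the $O(u)$ edges found. By~\ref{T1}, the expected number of choices is at most $e^{O(u)}y^{-b}$. By~\ref{T3}, the total weight of the choices for $A$ is at most $\binom{Cy^{1+\gamma}n^2}a(2p)^a\le e^{O(u)}y^{\gamma a}$. The probability is therefore at most $\sum_{u\le\delta N}\big(O(1)\,y^{\gamma\eta/4}\big)^u=o(1)$.
\end{proof}

\subsection{The first scheme}
Give every edge of $G$ an independent uniform \emph{tag} in $[0,1]$. The next lemma is the only place where we use collapsibility and the assumption of Theorem~\ref{thm:repair}.

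\begin{lemma}\label{lem:start}
There is a $C_1$ such that the following holds a.a.s.\ for every small $y>0$ and $x=y^{C_1}$. We can delete $O(yxN)$ edges with tags at most $x$, and $o(N)$ other edges, so that the rest of $G$ has a scheme in which $U$ is the set of edges with tags at most $x$.
\end{lemma}
\begin{proof}
Let $G_0$ consist of the edges with larger tags, and let $S$ be an independent copy of $G_{n,(c'-c)p_0}$. For most $S$, the graph $G_0\cup S$ has a proper colouring $\psi_S$ after the deletion of $o(N)$ edges. We fix $G_0$. By restricting to an event of probability $e^{-o(N)}$, we also fix the edges deleted from it. Call a pair \emph{free} if there are two colours in which it has no monochromatic page in $G_0$.

We claim that there is a $C_0$ with the following property. Conditioned on any subevent of probability at least $\exp(-y^{C_0}N)$, all but $yn^2$ pairs are free with probability at least $\exp(-\log^3(1/y))$.

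Suppose not. Reveal $O(n)$ bits about $\psi_S$ repeatedly, for as long as this causes a noticeable shift. The sum of the squares of the marginals increases each time, so we reveal $o(N)$ bits in all. Lemma~\ref{lem:pin}\ref{it:indep} then applies. Call an edge \emph{frozen} if it has some colour with probability at least $1-y^{C_0}$, and let $\psi$ be the partial colouring by these colours. Apart from $yn^2/10$ pairs, the pages on each pair form a book with at most $\log(1/y)$ pages. If such a pair is free with respect to $\psi$, then by independence it is free in $\psi_S$ with probability at least $y^{C_0\log(1/y)}-o(1)$. So, for a typical value of the revealed bits, $\Omega(yn^2)$ pairs carry monochromatic pages of $\psi$ in $r-1$ colours. In the language of~\cite{FKSS}, they are centres of rainbow stars.

With probability at least $1/2$, the colourings $\psi_S$ and $\psi$ disagree on $O(y^{C_0}N)$ edges. After we uncolour these, $\Omega(yn^2)$ rainbow stars remain, by Lemma~\ref{lem:count}. A \emph{rainbow constellation} consists of rainbow stars in the same $r-1$ colours whose centres form a copy of $H$, its \emph{base}. As $H$ is collapsible, each rainbow star admits a homomorphism from a rainbow constellation~\cite[Section~7.1]{FKSS}. The constellation lies in a blow-up of the star, so H\"older's inequality for the graphons and Lemma~\ref{lem:count} give $y^{O(1)}n^h$ rainbow constellations. The number of pages on a random pair has bounded moments, so there are $y^{O(1)}n^h$ distinct bases.

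All edges of a base in $S$ would be forced to the same colour. So $S$ contains no base, once $o(N)$ of its edges are deleted. By Janson's inequality~\cite{Jan}, this has probability at most $\exp(-y^{O(1)}N)$, with an exponent that does not depend on $C_0$. For large $C_0$, a union bound over the sets of disagreements gives a contradiction, and the claim follows.

Now take $C_1=C_0+1$ and reveal the edges with tags at most $x$ one by one. If the next edge is free with probability at least $\exp(-\log^3(1/y))$, condition on this. Otherwise, delete it. The claim applies throughout, so a.a.s.\ $O(yxN)$ edges are deleted. Delete also the $O(x^2N)$ new edges that share a copy with another one. Finally, choose any remaining $\psi_S$, and give each new edge two of its available colours. Every copy is safe.
\end{proof}

\subsection{Putting edges back}
A pair is \emph{$d$-simple} in a graph if its pages form a book with at most $d$ pages. A set $W$ of edges \emph{serves} a pair if, on each of its pages, the edges outside $W$ pass through one vertex. If $W\subseteq U$, then a served pair can be added to the scheme as an undecided edge.

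\begin{lemma}\label{lem:serve}
Let $G_0$ be typical, let $W$ be an $\eps$-random subset of it, and let $\cA$ be an event with $\Pr(W\in\cA)\ge e^{-t}$. Suppose that $\theta\ge Cy^{1+\gamma}$ and
\[
t+1\le\frac N{100(kd)^2}\min\big\{\eps y,\ \theta\eps^{kd}n^\gamma\big\}.
\]
Then all but $2\theta n^2$ of the $d$-simple pairs are served with probability at least $\eps^{kd}/4$, given $\cA$.
\end{lemma}
\begin{proof}
Suppose that a set $F$ of $2\theta n^2$ pairs fails. Let $B$ be the set of edges that lie in the books of more than $kd|F|/(yN)$ pairs of $F$, so that $|B|\le yN$. By~\ref{T3}, the complement of $B$ serves a set $F'\subseteq F$ of at least $\theta n^2$ pairs. For $f\in F'$, let $E_f$ be the set of edges of its book outside $B$, and put
\[
\Sigma=\sum_{f\in F'}\eps^{-|E_f|}\,\mathbf 1[E_f\subseteq W].
\]
Then $\Ex\Sigma=|F'|$. By the choice of $B$ and by~\ref{T2},
\[
\sum_{E_f\cap E_{f'}\ne\emptyset}\eps^{-|E_f\cap E_{f'}|}\le|F'|(kd)^2\Big(\frac{|F|}{\eps yN}+\frac{n^{2-\gamma}}{\eps^{kd}N}\Big).
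\]
Janson's inequality, with the weights treated as multiplicities, gives $\Pr(\Sigma\le|F'|/2)\le e^{-t-1}$. Hence $\Ex[\Sigma\mid\cA]\ge|F'|/4$, and some $f\in F'$ is served with probability at least $\eps^{kd}/4$.
\end{proof}

Fix $x\in(0,1]$ and integers $d,b,u$. An edge of $G$ is \emph{light} if it lies outside $\Kn(G)$ and in at most $d$ copies of $H$. Let $\Phi(\eps)$ be the least size of a set $R$ of light edges with tags at most $x$ that has the following property. After the deletion of at most $b$ further edges, $G-R$ has a scheme with $|U|\le u-|R|$ in which all edges of $\Kn(G)$, and all edges with tags at most $\eps$, are undecided.

\begin{lemma}\label{lem:round}
There are $\beta,\kappa>0$, depending only on $H$, such that the following holds. Let $j\ge1$ and $z=j/(xN)$. Suppose that $z$ and $d/\log(1/z)$ are small in terms of $C$, and that $\log(1/x)\le z^{-\beta}$. Put $\eps=\max\{xz^\beta,n^{-\beta/d}\}$. Then, for every $\eps_0\ge0$,
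\[
\Pr\big(G\text{ is typical},\ \Phi(\eps_0+\eps)\le j,\ \Phi(\eps_0)>(1-\kappa/d)j\big)\le z^{\kappa\max\{1,j/d\}}.
\]
\end{lemma}
\begin{proof}
Suppose that the event holds, and let $R$ attain $\Phi(\eps_0+\eps)$. Then $j/2<|R|\le j$. Let $R_1\subseteq R$ be a maximal subset with no two edges in a common copy, so that $a=|R_1|\ge|R|/(kd)$. Let $G_0=G-R$. The pairs of $R_1$ are $d$-simple in $G_0$, and $\Kn(G_0)=\Kn(G)$.

We sum over $G_0$, its edges with tags at most $\eps_0$, and $R$. Each edge of $R$ contributes a factor $px/(1-p)$. Every edge of $R\setminus R_1$ lies in one of the at most $d$ copies through some edge of $R_1$. By~\ref{T1}, the choices of $R$, given $R_1$, thus have total weight $e^{O(da)}$. The total weight for given $a$ is at most
\begin{equation}\label{eq:weight}
\big(O(xN)/a\big)^ae^{O(da)}\le z^{-(1+\beta)a}.
\end{equation}

The edges of $G_0$ with tags at most $\eps_0+\eps$ contain an independent $\eps$-random set $W$. Let $\cA$ be the family of all $W$ for which $G_0$ has a scheme as in the definition of $\Phi(\eps_0)$ in which $W$ is undecided as well. This family depends on $R$ only through $|R|$, and our event implies that $W\in\cA$. By~\eqref{eq:weight}, the terms with $\Pr(W\in\cA)\le z^{3j}$ contribute at most $z^j$.

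Suppose that $\Pr(W\in\cA)>z^{3j}$, and consider $a$ uniformly random pairs, one at a time. If the next pair is $d$-simple and is served with conditional probability at least $\eps^{kd}/4$, \emph{accept} it and condition on its being served. If it is $d$-simple and not accepted, \emph{refuse} it. The event on which we condition always has probability at least $e^{-t}$, where
\[
t=3j\log(1/z)+jkd\log(4/\eps)\le jz^{-2\beta}.
\]
If $\beta$ is small, Lemma~\ref{lem:serve} applies with $y=z^{1-4\beta}$ and $\theta=z^{1+\gamma/4}$; for its last condition, note that $z\ge n^{-2}$ and $\eps^{kd}\ge n^{-k\beta}$. So each pair is refused with conditional probability $O(\theta)$. The probability that at least $(1-\gamma/20)a$ pairs are refused is at most $z^{(1+\gamma/8)a}$.

If $R_1$, in some order, has fewer refusals, then a single $W\in\cA$ serves more than $\gamma a/20$ of its edges. We add these edges to the corresponding scheme as undecided edges. This shows that $\Phi(\eps_0)<j-\gamma a/20\le(1-\kappa/d)j$, contrary to our event. So, by~\eqref{eq:weight}, the remaining terms contribute at most $kda\cdot z^{(\gamma/8-\beta)a}$ for each $a\ge\max\{1,j/(2kd)\}$. The lemma follows.
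\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repair}]
Fix $C$, and then $\ell$ and $\delta$. Take $y$ small and put $x=y^{C_1}$ and $\rho=x^{2/\beta}$. The number of copies through an edge has a Poisson tail. So there is a $d=o(\log(1/y))$, as $y\to0$, such that a.a.s.\ at most $\rho N$ edges are not light or share a copy with an edge that is not light.

First use the parameters $x$, $b=2\rho N$, and $u=\delta N/2$. By Lemma~\ref{lem:start}, $\Phi(x)=O(yxN)$. Apply Lemma~\ref{lem:round} repeatedly, multiplying $j$ by $1-\kappa/d$ each time, until $j\le\rho N$. The values of $\eps$ add up to $O(dxy^\beta)\le x/2$. So a.a.s., if $G$ is typical, then $\Phi(x/2)\le\rho N$.

Take such a scheme. Restore all deleted edges that are not light, make all edges that are not light undecided, and delete the light edges that share a copy with one of them. Every remaining copy through an edge that is not light is entirely undecided. We obtain a scheme with at most $4\rho N$ deleted edges, all of them light.

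Now use the parameters $1$ in place of $x$, $b=0$, and $u=\delta N$. We have just shown that $\Phi(x/2)\le4\rho N$. Apply Lemma~\ref{lem:round} repeatedly until $j<1$. There are $O(\log n)$ rounds. The values of $\eps$ add up to $O(d\rho^\beta)+o(1)\le x/2$, and the error probabilities add up to $o(1)$. Hence $\Phi(0)=0$, and Lemma~\ref{lem:absorb} gives a proper colouring of $G$. Since $G$ is typical with probability arbitrarily close to one, the proof is complete.
\end{proof}

\end{document}
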